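# A polynomial bound for the minimal excluded minors for an orientable surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robertson and Seymour proved that every surface has finitely many minimal excluded minors, and Seymour bounded their order by a double exponential in the Euler genus $g$. Houdaigoui and Kawarabayashi recently stated a quasi-polynomial bound, and then an almost quadratic one. Both proofs rest on the assertion that an excluded minor has only $O(\log g)$ nested cycles. We show that this assertion is false for orientable surfaces, so that neither proof applies to them. The same examples have $\Omega(g^2)$ vertices, which rules out a linear bound.

We then prove, by a different method, that the excluded minors for every orientable surface have polynomially many edges. We study the curves along which two embeddings disagree, and confine the branch points of these curves, for all relevant embeddings at once, to a single set of polynomial size.

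## 1 Introduction

A graph is a *(minimal) excluded minor* for a surface if it does not embed in that surface but all its proper minors do. By the theorems of Kuratowski and Wagner, the sphere has two excluded minors. Robertson and Seymour [RS90] proved that every surface has finitely many, and shorter proofs were found by Thomassen [Tho97] and Mohar [Moh01]. The lists are unknown beyond the projective plane, so the main quantitative question is how large their members can be.

**Theorem 1.1 (Seymour [Sey93]).** *An excluded minor for a surface of Euler genus $g$ has at most $2^{2^k}$ vertices, where $k=(3g+9)^9$.*

Houdaigoui and Kawarabayashi [HK25] stated the bound $g^{O(\log^3 g)}$ and asked whether a polynomial bound holds. In [HK26] they stated the bound $g^{2+o(1)}$, to be compared with a lower bound of $\Omega(g)$.

Both papers are formulated for all surfaces, but their argument does not cover the orientable ones. Let $S_h$ be the orientable surface of genus $h$, whose Euler genus is $g=2h$. In [HK25, Section 4.2], an excluded minor is assumed to have Euler genus larger than $g$. The proof of [HK25, Lemma 5.3] then reaches its contradiction by adding twisted handles. For $S_h$ there is no contradiction, because the resulting surface need not be orientable. The following examples show that the conclusion itself fails.

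**Theorem 1.2.** *For every $h\ge1$, some projective planar graph with $(2h+2)(4h+3)$ edges and at least $(h+1)(4h+3)$ vertices is an excluded minor for $S_h$. It has an embedding in $S_{h+1}$ with $\lfloor h/2\rfloor$ disjoint nested contractible cycles.*

The first sentence is essentially a consequence of results of Fiedler, Huneke, Richter and Robertson [FHRR95] and of Randby [Ran97]. The second contradicts the $O(\log g)$ bound on nested cycles in [HK25, Proposition 5.5], on which both [HK25] and [HK26] depend. To our knowledge, Theorem 1.1 is therefore still the best bound that has been proved for orientable surfaces.

Our main result answers the question of [HK25] for these surfaces.

**Theorem 1.3.** *There is an absolute constant $c$ such that, for every $h\ge0$, every excluded minor for $S_h$ has at most $(h+2)^c$ edges.*

The constant given by the proof is large, and we do not obtain the optimal exponent. Theorem 1.2 shows that it is at least $2$.

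**Corollary 1.4.**

1. *Every graph of genus $h$ has a minor of genus $h$ with $(h+2)^{O(1)}$ edges.*
2. *Every minimal excluded topological minor for $S_h$ has $(h+2)^{O(1)}$ edges.*
3. *The excluded minors for $S_h$ can be listed in time $2^{(h+2)^{O(1)}}$.*

The first item is immediate, and the third follows by exhaustive search. For the second, such a graph has minimum degree at least three and becomes an excluded minor by contractions alone. It thus has at most three times as many edges as that minor.

Let us indicate where the ingredients come from. As in [HK25], we compare a fixed embedding of an excluded minor with embeddings of its minors. Curves across which the orientation reverses govern the orientable genus in [FHRR95], [Moh98] and [MS03]. Our treatment of nested cycles follows [Sey93] and [Tho97], and Proposition 5.1 is a pumping argument of the kind used by Lagergren [Lag98]. Lemma 4.3 is the classical lens argument of Steinitz; see also [Sch92]. Pilipczuk, Pilipczuk, Sankowski and van Leeuwen [PPSL18] faced a related problem of locating branch points, for Steiner trees in a disk. The main new tools are a counting theorem for tripods in planar graphs (Proposition 5.4) and an isoperimetric inequality for the disagreement between two embeddings (Proposition 6.4).

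## 2 Overview of the proof and the paper

Let $G$ be an excluded minor for $S_h$, with an embedding $\Sigma$ in $S_{h+1}$. Let $G'$ be obtained by deleting or contracting one edge. An embedding of $G'$ in $S_h$ agrees with $\Sigma$ in some regions and with the mirror image of $\Sigma$ in others. These regions are separated by a *defect graph*. Since twisted handles are not available, the defect graph may contain long curves that cannot be removed. The proof has three steps.

- **We cut the surface into a disk with a boundary of polynomial length (Subsections 5.1 and 5.2).**
- **We show that only polynomially many places can be branch points of an optimal defect graph (Subsections 6.1 to 6.3).** Two defect curves cannot stay close for long, since cancelling them would lower the genus. From a branch point we thus obtain three diverging paths to the boundary. A planar graph has few centers of such configurations.
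- **We cut through all these places and remove a lens (Subsection 6.4).** Every optimal defect graph now consists of shortest paths between boundary points. If the disk is large, some deletion or contraction preserves all boundary distances. We then move the defect graph away from that edge and embed $G$ in $S_h$, a contradiction.

Section 3 fixes the notation and Section 4 collects elementary facts. Section 5 contains three structural tools, and Section 6 the main proof. Section 7 discusses what remains open. Theorem 1.2 is proved in the appendix.

## 3 Definitions and notations

### Basics

We refer to [MT01] for standard facts on bridges, surfaces and Menger's theorem. *Genus* always means orientable genus. A quantity is *polynomial* if it is at most $(h+2)^{O(1)}$. Minors may have parallel edges.

### Embeddings

An *embedding* $\Pi$ assigns to each vertex a cyclic permutation of its half-edges. An *angle* is a pair $(a,\Pi(a))$ of consecutive half-edges. We write $\chi(\Pi)=|V|-|E|+|F|$, where an isolated vertex has one angle and one face.

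Deleting an edge or contracting a non-loop edge does not decrease $\chi$. Identifying two vertices at chosen angles leaves $\chi$ unchanged if the angles lie on the same face. Otherwise it merges two faces and lowers $\chi$ by $2$. The genera of the embeddings induced on disjoint subgraphs sum to at most the genus of $\Pi$.

### Radial graphs and cut graphs

Let $\Sigma$ be a cellular embedding of $G$. Its *radial graph* $R$ has one *node* for each vertex and each face. It has one edge for each angle of $\Sigma$, joining the vertex and the face of that angle. We call these edges *corners*. The faces of $R$ are *quadrangles*, one around each edge of $G$.

A *cut graph* is a connected subgraph $B$ of $R$ whose complement in the surface is an open disk. Cutting along $B$ turns $R$ into a plane graph $R_B$ with an outer cycle $\partial$ of length $2|E(B)|$. It turns $G$ into a plane graph $G_B$ with the same edges as $G$. A node of $B$ may have several copies on $\partial$, and every other node has one copy. We obtain a planar graph $T_B$ from $R_B$ by adding in each quadrangle a center adjacent to its four nodes.

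### Elementary minors

An *elementary minor* is a graph $G'=G-e$ or $G'=G/e$. Let $p,p'$ be the two faces at $e$ in the first case, and the two ends of $e$ in the second. We call $G'$ *admissible* for $B$ if $p$ and $p'$ are not both in $B$.

An admissible $G'$ inherits a cellular embedding, still denoted $\Sigma$. Its radial graph $R'$ arises by collapsing the quadrangle of $e$, so that $p$ and $p'$ become one node $z$. The graph $B$ is also a cut graph of $R'$, which defines $R'_B$ and $G'_B$.

## 4 Preliminary results

### 4.1 Basic results on embedded graphs

**Lemma 4.1.** *Let $a_1,\dots,a_k,a'_1,\dots,a'_k$ be angles at distinct vertices. Suppose that $a_1,\dots,a_k$ occur in this order on a subwalk of a face. Suppose that $a'_1,\dots,a'_k$ occur, in this order or in reverse, on another such subwalk having no angle in common with the first. Identifying $a_i$ with $a'_i$ for all $i$ lowers $\chi$ by at most $2\lceil k/2\rceil$, and by at most $2$ in the reverse case.*

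*Proof.* Make the identifications in order. If the $i$th one merges two faces, then $a_{i+1}$ and $a'_{i+1}$ lie on the merged face. In the reverse case they lie on a common face whatever happened at step $i$. ∎

**Lemma 4.2.** *Consider a simple planar bipartite graph with sides $X$ and $Y$. If every node of $Y$ has degree at least two, and any two nodes of $X$ have at most four common neighbors, then the graph has $O(|X|)$ edges.*

*Proof.* Replace each node of $Y$ by a path through its neighbors in their cyclic order. This gives a planar multigraph on $X$ with multiplicities at most four and at least half as many edges. ∎

**Lemma 4.3.** *Let a simple plane graph have an outer cycle of length $b$ and more than $b^2/8$ inner faces, all bounded by $4$-cycles. Then some inner face has opposite nodes $p,p'$, with $p$ not on the outer cycle, whose identification changes no distance between nodes of the outer cycle.*

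*Proof.* In each inner face, join the midpoints of opposite sides. This gives a system of curves with one crossing per inner face and one region per node. Exactly $b/2$ of the curves are not closed. By the number of crossings, some curve is closed, or crosses itself, or crosses another twice. In each case some disk is bounded by one or two arcs of curves. Take a minimal such disk.

By minimality, every piece of curve inside it joins two different sides. A disk with one side would thus be empty and give a node of degree one. So the disk has two sides. At one of their two common ends, let $p$ be the region inside the disk and $p'$ the opposite region.

Consider a walk between outer nodes that jumps from $p'$ to $p$. It later leaves the disk through a side $\alpha$. Let $k$ be the number of crossings on $\alpha$ between the jump and the exit. The $k$ curves through these crossings separate $p$ from the exit within the disk, so this part of the walk has length at least $k+1$. We can replace it by the walk of length $k+1$ that runs from $p'$ along the outside of $\alpha$. ∎

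### 4.2 Basic results on excluded minors

An excluded minor for $S_h$ has genus $h+1$, since an edge can be added on a new handle. Genus is additive over blocks [BHKY62]. Hence an excluded minor has at most $h+1$ blocks, and each is an excluded minor for some $S_{h'}$ with $h'\le h$. It suffices to prove Theorem 1.3 for $2$-connected graphs.

**Until the end of Section 6, $G$ is a $2$-connected excluded minor for $S_h$, with a fixed embedding $\Sigma$ in $S_{h+1}$ and radial graph $R$.**

**Lemma 4.4.** *Let a subgraph of $G$ meet the remaining edges in at most two vertices. If it can be drawn in a disk with these vertices on the boundary, then it has at most one edge. In particular, $G$ is simple and has minimum degree at least three.*

*Proof.* Otherwise replace the subgraph by a single edge. By $2$-connectivity this gives a proper minor of $G$. Embed that minor in $S_h$ and draw the subgraph along the edge. ∎

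**Lemma 4.5.** *Let $G'$ be admissible for a cut graph $B$. No closed walk of length two in $R$ or $R'$ bounds an open disk. The graphs $R_B$ and $R'_B$ are simple, and two nodes of $R'_B$ have at most four common neighbors.*

*Proof.* By Lemma 4.4, an open disk bounded by a closed walk of $R$ of length at most four is a single quadrangle. A disk bounded by a closed walk of length two in $R'$ lifts to a disk of the same kind in $R$, or to a disk with boundary length four that contains $e$ and another edge. Neither is possible. It also follows that $R_B$ contains no $K_{2,3}$, which gives the last assertion. ∎

## 5 Structural tools for the main proof

### 5.1 Chains of small separations

The *boundary* of an edge set $A$ is the set of vertices incident both with $A$ and with its complement.

**Proposition 5.1.** *Fix $w$. Let $A_0\subsetneq\dots\subsetneq A_m$ be nonempty edge sets of $G$, with boundaries $X_i$ of size at most $w$, such that $A_m$ forms a planar graph. Then $m$ is polynomial, with an exponent depending on $w$.*

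*Proof.* Constants in this proof may depend on $w$. We use induction on $w$. There is no such chain for $w=0$.

Divide the chain into about $\sqrt m$ disjoint intervals. If each has an edge set with a boundary smaller than $w$ between its first and last sets, we apply induction to these edge sets. Otherwise we pass to an interval that has none. By Menger's theorem, we may thus assume that there are $w$ disjoint paths from $X_0$ to $X_m$, using only edges of $A_m\setminus A_0$. Each of them meets each $X_i$ exactly once.

For an interval $I=[i,j]$, let $Y(I)$ be the graph formed by $A_j\setminus A_i$ and the *terminals* $X_i\cup X_j$. Label each terminal by its path and its side. A terminal has two labels if it lies in $X_i\cap X_j$.

Removing the terminals from $Y(I)$ leaves $O(1)$ components. Indeed, each component has at least two neighbors. Planarity bounds the number with at least three. By planarity and Lemma 4.4, no two components have the same pair of neighbors.

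*Step 1: a homogeneous interval.* Let $a$ be a constant, determined in Step 2. A *context* $J$ consists of at most $a$ new edges, each joining a labelled terminal to a new vertex, with prescribed rotations at the new vertices. There are $O(1)$ contexts. Let $\varphi_J(I)$ be the largest value of $\chi$ over embeddings of $Y(I)\cup J$ with these rotations.

Since $Y(I)$ is planar and has at most $2w$ components, $|\varphi_J(I)|=O(1)$. If $I'\subseteq I$, then $Y(I')$ is a labelled minor of $Y(I)$, obtained by contracting along the paths. Hence $\varphi_J(I')\ge\varphi_J(I)$. The set of paths whose two terminals coincide can also only grow.

Put $M=h+2$. After shrinking the interval $O(1)$ times by a factor of about $M+1$, we obtain an interval $I$ containing consecutive intervals $I_0,\dots,I_M$ such that all these data are the same for $I$ and for every $I_k$. If $m$ exceeds a suitable polynomial, then $Y(I_0)$ has more than $w$ edges. As $G$ has minimum degree at least three, one of them, say $e$, is on none of the paths. Let $\Pi$ embed $G-e$ in $S_h$, and write $Y_k=Y(I_k)$.

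*Step 2: few alternations.* At each terminal of $Y_k$, the half-edges of $Y_k$ form maximal runs in the rotation of $\Pi$. We claim that for some $k\ge1$ there are only $O(1)$ runs in total.

Let $X$ consist of the ends of $e$ and the terminals of $Y_1,\dots,Y_M$. Choose one edge from each run. For each $k$, discard the $O(1)$ chosen edges that join two terminals. Contract a spanning tree of each component of each $Y_k$ minus its terminals. The chosen edges, the contracted trees and $X$ form a multigraph in $S_h$ with $O(M)$ vertices.

Suppose that two parallel edges, at a terminal $x$ of $Y_k$, bound a disk containing no vertex of this multigraph. They come from different runs, so an edge outside $Y_k$ enters the disk at $x$. A path that starts with this edge and does not return to $x$ can reach $Y_k$ only through $X$. It therefore stays in the disk and avoids the ends of $e$. Then $x$ is a cutvertex of $G$, a contradiction.

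By Euler's formula the multigraph has $O(M+h)=O(M)$ edges. The claim follows by averaging. Choose $a$ so that the half-edges outside this $Y_k$ form at most $a$ runs at its terminals.

*Step 3: replacement.* Reduce $Y(I)$ to $Y_k$ inside $G-e$, by contracting along the paths and removing the other edges. We obtain an embedding with $\chi\ge2-2h$ and at most $a$ outside runs at the terminals.

Split each outside run off onto a new vertex, joined to its terminal by a new edge. The outside graph now meets $Y_k$ only through these edges. Replace it by one vertex for each of its faces that contains new edges, with the rotation given by that face. This defines a context $J$ and changes $\chi$ by an amount that depends only on the outside graph.

Since $\varphi_J(I)=\varphi_J(I_k)$, we can replace $Y_k$ by $Y(I)$ without lowering $\chi$. Restoring the outside graph and contracting the new edges embeds $G$ in $S_h$, a contradiction. ∎

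**Corollary 5.2.** *Fix $\ell$. For every cut graph $B$, two distinct nodes of $T_B$ are joined by polynomially many paths of length at most $\ell$.*

*Proof.* Otherwise apply the sunflower lemma [ER60] to the node sets of these paths. Each nonempty petal contains the interior of a subpath between two nodes of the kernel. We get more than any prescribed polynomial number of internally disjoint paths $Q_0,Q_1,\dots$ of length at most $\ell$ between two nodes $x,y$. Number them in their planar order and discard the two outermost. The region spanned by the rest meets $\partial$ at most in $x$ and $y$.

Let $A_i$ be the set of edges of $G$ whose centers lie in the closed region between $Q_1$ and $Q_{2i+2}$. These sets increase strictly and have boundaries of size $O(\ell)$. They form planar graphs, even if $x$ and $y$ are copies of one vertex. This contradicts Proposition 5.1. ∎

### 5.2 Nested and homotopic cycles

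**Proposition 5.3.** *The embedding $\Sigma$ has at most $3h+3$ disjoint nested contractible cycles, and $R$ has polynomial diameter.*

*Proof.* We first describe a construction. Let $C_0,\dots,C_{3h+3}$ be disjoint cycles of $G$, from left to right around a cylinder. Let $e$ be an edge of the last one, and let $\Pi$ embed $G-e$ in $S_h$. For some $i\le h$, the part $Y$ of $G$ from $C_{3i}$ to $C_{3i+2}$ has genus zero in $\Pi$.

Choose a cycle $C$ around the cylinder, between $C_{3i}$ and $C_{3i+1}$, disjoint from $C_{3i}$ and as far left as possible. By this choice and $2$-connectivity, the only bridge of $C$ in $Y$ on the left is the bridge $L$ containing $C_{3i}$. In $\Pi$, therefore, all edges that meet $C$ from the left lie on one side of $C$. Call the other side *free*.

If the right side of $C$ is a disk, erase its contents and redraw them in a collar on the free side. This embeds $G$ in $S_h$, and proves the first assertion.

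Next take a node of $R$ and lift it to the universal cover. Every second distance level from this node contains a cycle of the lift of $G$ surrounding it. By the first assertion, some ball of radius $O(h)$ does not project injectively. Hence every node is within distance $O(h)$ of a noncontractible cycle of $R$ of length $O(h)$.

Suppose that the diameter exceeds a suitable polynomial. We then find many such cycles far apart from each other. They fall into $O(h+1)$ homotopy classes, so many of them lie around one cylinder. Between two consecutive ones there is a cycle of $G$ around the cylinder.

By Proposition 5.1, only polynomially many disjoint curves around the cylinder can meet $G$ in at most two vertices and have edges between any two of them. We can thus pass to a subcylinder with the following properties:

- the maximum number $w$ of disjoint paths between its ends satisfies $3\le w=O(h)$;
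- it has at least $w+6h+8$ disjoint cycles of $G$ around it.

By Menger's theorem, a curve $N$ around the subcylinder meets $G$ in exactly $w$ vertices, one on each of $w$ such paths. We may assume that $3h+4$ of the cycles lie strictly to the left of $N$. Apply the construction to them, choosing $e$ off the $w$ paths.

Let $L'$ be the bridge of $C$ in $Y$ that contains $C_{3i+2}$. Suppose that it lies on the same side as $L$ in $\Pi$. Then the attachments of $L$ lie between two consecutive attachments $x,y$ of $L'$. Every other bridge lies on the same side as $L'$ in $\Sigma$, so it also attaches between two consecutive attachments of $L'$. Hence $\{x,y\}$ separates $C_{3i}$ from $C_{3i+2}$ in $Y$, contrary to $w\ge3$.

So $L'$ lies on the free side, and so do the last edges by which the $w$ paths leave $C$. Erase everything between $C$ and $N$ except these final subpaths. Redraw the erased cylinder in a collar on the free side, and drag its $w$ vertices on $N$ along the subpaths to their old positions. This embeds $G$ in $S_h$, a contradiction. ∎

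Fix a breadth-first spanning tree of $R$. Some $2h+2$ further edges, together with the tree paths from their ends to the root, form a cut graph $B_0$ of polynomial size. Adding tree paths gives larger cut graphs. Thus *any polynomial set of nodes can be added to such a cut graph while keeping its size polynomial*.

### 5.3 Diverging tripods

A *tripod* consists of three paths, its *arms*, that start at a common *center* and are otherwise disjoint. The *position* of a node is its distance from the center along its arm. A tripod is *$(C,\rho)$-diverging* if any two nodes $x,y$ on different arms, at positions $s$ and $t$, satisfy
$$s+t\le C\operatorname{dist}(x,y)+\rho .$$

**Proposition 5.4.** *Fix $C\ge1$. In a planar graph, the $(C,\rho)$-diverging tripods with three prescribed ends and arms of length at most $L$ have at most $2^{O(\rho+\log(L+1))}$ distinct centers.*

*Proof.* Put $s_0=0$ and
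$$\delta_k=\left\lfloor\frac{\max(s_k-\rho,0)}{7C}\right\rfloor,\qquad s_{k+1}=s_k+1+\delta_k .$$
Then $1+\delta_{k+1}\le2(1+\delta_k)$, and $s_k>L$ for some $k=O(\rho+\log(L+1))$.

A *state* consists of three nodes $x_1,x_2,x_3$ and three integers $k_1,k_2,k_3\ge0$. Its *weight* is $k_1+k_2+k_3$. A diverging tripod *fits* the state if, for each $i$, its $i$th arm has length in $[s_{k_i},s_{k_i+1})$ and ends within distance $\delta_{k_i}$ of $x_i$. It suffices to prove that the tripods fitting a state of weight $k$ have at most $100^k$ centers.

We use induction on $k$. If some $k_i=0$, the center is $x_i$. Otherwise, take $n$ fitting tripods with distinct centers. The *body* of a tripod consists of the nodes at positions less than $s_{k_i}$ on arm $i$, for $i=1,2,3$.

We claim that no three bodies are pairwise disjoint. Let $U_i$ be the ball of radius $2\delta_{k_i}$ around $x_i$. It contains the part of arm $i$ outside the body, and it lies within distance $3\delta_{k_i}$ of the end of that arm. If $\delta_{k_i}=0$, it consists of that end alone. If $\delta_{k_i}>0$, the arm has length at least $\rho+7C\delta_{k_i}$, so its end is at distance at least $7\delta_{k_i}$ from the other arms.

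Thus the three balls are disjoint, and $U_i$ avoids the arms other than arm $i$. Stop each arm just before it first enters its ball. Three disjoint bodies and the three balls would now give a $K_{3,3}$ minor. This proves the claim.

By Mantel's theorem, at least $n(n-2)/4$ pairs of bodies meet. Choose a common node for each such pair. The *depth* of a node at position $s$ on arm $i$ is $s_{k_i}-s$. Direct each pair towards a tripod in which the common node has the smaller depth, breaking ties arbitrarily. Some tripod $P$ receives at least $(n-2)/4$ arcs.

Let $P'$ send an arc to $P$, with common node $y$ on arm $i$ of $P'$. Truncate this arm at $y$. Its new length lies in $[s_{k_i-r},s_{k_i-r+1})$ for some $r\ge1$. The depth of $y$ in $P$ is at most
$$s_{k_i}-s_{k_i-r}\le2^r(1+\delta_{k_i-r}).$$
So $y$ is within distance $\delta_{k_i-r}$ of one of $3\cdot2^r$ nodes of $P$, which depend only on $i$ and $r$. The truncated tripod fits the corresponding state of weight $k-r$. By induction,
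$$n\le2+4\cdot3\sum_{r\ge1}3\cdot2^r\,100^{k-r}\le100^k.\qquad∎$$

## 6 Main proof

In Subsections 6.1 and 6.2, $B$ is any cut graph and $G'$ is admissible for $B$.

### 6.1 The defect graph

A *marked embedding* of $G'$ is an embedding $\Pi$ together with a sign $+$ or $-$ on each edge. A corner $(a,b)$, where $b=\Sigma(a)$, is *good* in two cases:

- both its edges have sign $+$ and $\Pi(a)=b$;
- both its edges have sign $-$ and $\Pi(b)=a$.

The other corners, with their ends, form the *defect graph* $K\subseteq R'$. We also view $K$ in $R'_B$.

A marked embedding is *optimal* if it minimizes first the genus, then the number of faces of $\Sigma$ that are nodes of $K$, and then the number of edges of $K$. This notion does not depend on $B$. An optimal marked embedding has genus at most $h$.

The corners of $K$ divide the boundary of each face in $K$ into *sectors*. The edges of a sector have a common sign, and the sector is a facial subwalk of $\Pi$ in the direction given by that sign. Every face of $\Pi$ is either a face of $\Sigma$ outside $K$ or a cyclic sequence of sectors. In the second case we call it *new*.

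The first lemma moves the defect graph at no cost in genus.

**Lemma 6.1.** *Let two paths $W,Q$ with ends $x,y$ form a cycle of $R'_B$ bounding a closed disk $D$. Suppose that $Q$ is a shortest $x$–$y$ path in $D$, and that no inner node of $W$ lies on $\partial$ or on an edge of $K$ outside $D$. Then some marked embedding of no larger genus has its defect graph contained in $(K\setminus D)\cup Q$.*

*Proof.* Let $H$ be the part of $G'_B$ in $D$. There are disjoint paths in $H-\{x,y\}$ from all the inner vertices of $Q$ to inner vertices of $W$. Otherwise the planar form of Menger's theorem gives an $x$–$y$ path of $R'_B$ in $D$ with fewer inner vertices than $Q$. We stop each path at its first vertex on $W$.

All corners outside $D$ at inner nodes of $W$ are good. Hence the edges of $G'$ along the outside of $W$ have a common sign $\sigma$. Once $H$ is erased from $\Pi$, these edges form a facial subwalk, in the direction given by $\sigma$. The only erased half-edges in its inner angles are those at the inner vertices of $W$.

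Erase $H$ except for the disjoint paths. They arrive at this subwalk in the order of their ends on $Q$. Draw $H$ in a thin strip along the subwalk, as in $\Sigma$ if $\sigma=+$ and as its mirror image otherwise. Then drag each inner vertex of $Q$ along its path to its old position. This draws $G'$ in the same surface.

Give all edges of $H$ the sign $\sigma$. Every corner in $D$ that is not on $Q$ is now good, and no good corner outside $D$ has been disturbed. ∎

From now on the marked embedding is optimal. Let $\Gamma$ be a cycle of $R'_B$ bounding a disk $D$. An *attachment* of $\Gamma$ is a node of $\Gamma$ that lies on $\partial$, on an edge of $K$ outside $D$, or on an edge of $\Gamma$ outside $K$. A *stretch* is a subpath of $\Gamma$ between consecutive attachments.

**Lemma 6.2.**

1. *A subpath of $\Gamma$ with no attachment as an inner node is a shortest path in $D$.*
2. *A path of $K$ whose inner nodes avoid $\partial$ and have degree two in $K$ is a shortest path in $R'_B$.*
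3. *Every cycle of $K$ has at least three attachments.*

*Proof.* If (1) or (2) fails, some subpath $W$ is longer than a shortest path $Q$ with the same ends that is internally disjoint from it. Lemma 6.1 removes the inner faces of $W$ from $K$ and adds fewer faces. This contradicts optimality.

If (3) fails, write the cycle as $W\cup Q$, with all attachments among the two common ends. Both paths are shortest in $D$ by (1). Lemma 6.1 replaces $K$ by a proper subgraph, again a contradiction. ∎

**Lemma 6.3.** *No closed walk of $G'_B$ is a subwalk of a new face. Every node of $K$ outside $\partial$ has degree at least two in $K$.*

*Proof.* Since $G'$ has minimum degree at least two, such a walk would have a cycle $C$ of $G'_B$ as a subwalk. Let $C$ start and end at $x$. Call a face of $\Sigma$ *kept* if it is not in $K$.

Delete everything strictly inside $C$. The kept faces outside $C$ remain faces. Suppose that $C$ is not yet a whole face. Exchange two successors in the rotation at $x$ so that $C$ closes up. This creates one more face, and splits the rotation at $x$ into two cycles.

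Each of these two cycles has an angle that belongs neither to $C$ nor to a kept face. Indeed, consecutive angles of those faces follow the restriction of $\Sigma$ in a constant direction, so they can close up only around the whole vertex. Exchange the successors at two such angles, one in each cycle. This restores a single rotation and loses at most one face.

Now $C$ is a face, and the genus has not increased. Draw the deleted part inside it. All faces of $\Sigma$ inside $C$, and all kept faces outside $C$, are faces of the resulting embedding. Their directions give consistent signs to their edges, because no edge is traversed twice in the same direction. By optimality, all faces inside $C$ must have been kept already.

Those faces have a common sign, and they traverse $C$ in the direction opposite to the new face. At each vertex of $C$ other than $x$, their angles and the angle of the new face therefore form the entire rotation. So $C$ and its inside meet the rest of $G'$ only at $x$. The face of $\Sigma$ around $C$ then yields a closed walk of length two in $R'$ bounding a disk. This contradicts Lemma 4.5.

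Finally, a face of degree one in $K$ outside $\partial$ would have a closed sector. At a vertex, if all corners but one are good, then so is the last. ∎

A *junction* is a node outside $\partial$ of degree at least three in $K$. The *skeleton* of $K$ is obtained by suppressing the nodes of degree two outside $\partial$. Its nodes are the junctions and the nodes of $K$ on $\partial$. Its edges correspond to paths of $K$, which we call *segments*.

### 6.2 An isoperimetric inequality

Consider either one cycle of $R'_B$, or several cycles of $K$ whose closed disks pairwise share at most one node. Let $N$ be a set of attachments that includes all those on $\partial$. Let $t$ be an upper bound for both of the following:

- the sum, over the cycles, of their numbers of attachments;
- the number of edges of $K$ outside the disks that meet an attachment not in $N$.

A sector is *local* if it lies in one of the disks, or if it is the outer sector of a face on one of the cycles that is not an attachment. A *strand* is a maximal sequence of local sectors that are consecutive in a face of $\Pi$ and meet at vertices outside $N$. A strand is a walk in $G'_B$. By Lemma 6.3 it is not closed, so it has two ends.

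Let $\lambda$ be the number of faces in $K$ that lie in the closed disks. Such a face is *near* if an edge of $K$ in the disks joins it to a vertex of $N$, and *far* otherwise.

**Proposition 6.4.** *There is an absolute constant $c_1$ such that:*

1. *the cycles have total length $O(t)$;*
2. *there are $O(t)$ far faces;*
3. *at least $\lambda/2-O(t)$ strands have at most $c_1$ sectors and have both ends at vertices of $N$.*

*Proof.* Let $2n$ be the total length of the cycles, and $s$ the number of strands. Let $v$ and $f$ count the vertices and faces strictly inside the disks. Let $\lambda_0$ of these faces be in $K$. Let $H$ be the set of edges of $G'$ in the disks. By Euler's formula, $|H|=v+f+n-O(t)$. Let $\Pi_0$ be obtained from $\Pi$ by deleting $H$ and the $v$ inner vertices. We compare $\chi(\Pi)$ with $\chi(\Pi_0)$ in two ways.

*Counting faces.* Consider a nonlocal sector that uses an edge of $H$ or ends with a corner in the disks. It must reach a corner of one of the cycles at an attachment. There are thus $O(t)$ such *exceptional* sectors.

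A face of $\Pi$ that meets $H$ is a face of $\Sigma$ outside $K$, or contains an exceptional sector, or contains a strand. There are at most $(f-\lambda_0)+s+O(t)$ such faces. All other faces survive in $\Pi_0$. Therefore
$$\chi(\Pi)\le\chi(\Pi_0)+s-\lambda_0-n+O(t).$$

*Gluing the disks back.* Take the plane embedding of the part of $G'_B$ in each disk. Identify its boundary vertices with their counterparts in $\Pi_0$. As in the proof of Lemma 6.1, the inner vertices of a stretch occur consecutively along a facial subwalk of $\Pi_0$.

By Lemma 4.1, a stretch with $k$ inner vertices lowers $\chi$ by at most $2$ for one orientation of its disk, and by at most $k+1$ for the other. Choose the better orientation for each disk, and identify the attachments last. Since $\Pi$ has minimum genus,
$$\chi(\Pi)\ge\chi(\Pi_0)-n/2-O(t).$$
Combining the two inequalities gives
$$s\ge\lambda_0+n/2-O(t).\tag{$*$}$$

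*Counting ends of strands.* If a strand ends at a vertex outside $N$, then the adjacent sector is exceptional or begins with a corner outside the disks. There are $O(t)$ such ends.

Every other end uses an edge of $K$ in the disks at a vertex of $N$. Each edge of $K$ is an end of two sectors. By Lemmas 4.2 and 4.5, the number of these edges exceeds the number of near faces by $O(t)$. So $s$ is at most the number of near faces plus $O(t)$.

Only $O(t)$ near faces lie on the cycles. Indeed, by planarity there are $O(t)$ pairs of an attachment and a stretch that are adjacent inside a disk. Each pair accounts for at most two faces, by Lemma 6.2(1).

If $\lambda_1$ far faces lie strictly inside the disks, we obtain $s\le\lambda_0-\lambda_1+O(t)$. With $(*)$ this gives $\lambda_1+n/2=O(t)$, which proves (1) and (2).

It also gives $s\ge\lambda-O(t)$. By Lemmas 4.2 and 6.3, the disks contain $O(\lambda+t)$ edges of $K$, so there are $O(\lambda+t)$ local sectors. For large $c_1$, at most $(\lambda+t)/2$ strands have more than $c_1$ sectors. This proves (3). ∎

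A tripod of $K$ is *short* if its arms end on $\partial$, avoid $\partial$ otherwise, and contain $O(\log(h+2))$ junctions. Its segments may be long.

**Corollary 6.5.** *Let $B$ have polynomial size. There is a polynomial set $Z$ of nodes of $R$ with the following property. For every admissible $G'$ and every optimal marked embedding of $G'$, every center of a short tripod is the image of a node of $Z$.*

*Proof.* Let $P$ be the union of two arms of a short tripod. Let $Q$ be a shortest path of $R'_B$ between two nodes $x,y$ of $P$. Split $Q$ at its nodes on $P$. Each piece is an edge of $P$, or forms a cycle with the subpath of $P$ between its ends. The attachments of this cycle are nodes of the piece or junctions of the subpath.

Some of these subpaths cover $P[x,y]$ with bounded multiplicity. Apply Proposition 6.4(1) to each of the corresponding cycles, with $N$ the set of all its attachments. We find that $P[x,y]$ has length $O(|Q|+\log(h+2))$. In particular, the arms have polynomial length.

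Lift the tripod to $T_B$, passing through the center of the collapsed quadrangle if necessary. If its center is $z$, use as center whichever of $p,p'$ carries at least two arms. The lift has at most two more edges, and distances between nodes of $R_B$ are at least as large in $T_B$ as in $R'_B$. The lift is thus $(O(1),O(\log(h+2)))$-diverging.

The graph $T_B$ does not depend on $G'$. Apply Proposition 5.4 to every triple of nodes of $\partial$. ∎

A *separator* for a connected set $S$ of junctions is a set of skeleton nodes, disjoint from $S$, that meets every path of the skeleton from $S$ to $\partial$.

**Corollary 6.6.** *Let $N$ be a minimal separator for $S$, and let $S^+\supseteq S$ be the component of the skeleton minus $N$. Then:*

1. *$|N|\ge3$;*
2. *all but $O(|N|)$ nodes of $S^+$ are within distance two of $N$ in $K$;*
3. *every vertex in $S^+$ has degree $O(|N|)$ in $K$;*
4. *for a suitable family of disks meeting $\partial$ only in $N$, there are $\Omega(|S^+|)-O(|N|)$ strands with at most $c_1$ sectors and both ends at vertices of $N$.*

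*Proof.* Let $K^+$ be the union of the segments with an end in $S^+$. Take the maximal disks bounded by cycles of $K^+$. By minimality, each node of $N$ has a path to $\partial$ that otherwise avoids $K^+$. So no node of $N$ is strictly inside a disk.

The disks, their attachments and the skeleton nodes of $K^+$ outside the disks are the nodes of a tree. Its edges are the incidences and the segments outside the disks. In this tree:

- every leaf is in $N$;
- every disk has degree at least three, by Lemma 6.2(3);
- every node of $S^+$ outside the disks has degree at least three;
- every attachment is adjacent to a disk.

Hence $|N|\ge3$ and the tree has size $O(|N|)$. Proposition 6.4 applies with $t=O(|N|)$ and the nodes of $N$ on the cycles.

There are $O(|N|)$ far faces. By Lemma 4.2, there are also $O(|N|)$ vertices of $K$ in the disks all of whose neighbors in $K$ are far faces. This gives (2). A vertex of $S^+$ is adjacent to at most $4|N|$ near faces by Lemma 4.5, which gives (3). Finally, $|S^+|=O(\lambda+|N|)$ by Lemma 4.2, which gives (4). ∎

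### 6.3 Locating the junctions

Corollary 6.6 allows many junctions close to two vertices of high degree. We therefore locate these vertices first. A vertex is *heavy* if its degree in $K\subseteq R'$ is at least a sufficiently large constant $c_0$.

**Lemma 6.7.** *With respect to $B_0$, every heavy vertex $x$ outside $\partial$ is the center of a short tripod.*

*Proof.* We work in the skeleton and choose the arms one at a time. Each is a shortest path from $x$ to $\partial$ in the graph obtained by deleting the earlier arms, except for $x$. We must show that it exists and has $O(\log(h+2))$ nodes.

Let $U_i$ be the ball of radius $i$ around $x$ in that graph. As long as $U_i$ avoids $\partial$, let $\kappa_i$ be the minimum size of a separator for $U_i$ in the whole skeleton. Then $\kappa_i\le|\partial|$, and $\kappa_0=\Omega(c_0)$ by Corollary 6.6(3).

Fix a large constant $d$, and suppose that $U_{i+d}$ avoids $\partial$. Let $X$ consist of the first $i+d+1$ nodes after $x$ on each earlier arm. As these arms were shortest paths, $X$ contains all their neighbors of $U_{i+d}$.

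Take $\kappa_i$ disjoint paths outside $U_i$ that lead from its neighborhood to $\partial$, with only their first nodes adjacent to $U_i$. Discard a path if it meets $X$, or if a node other than its first is within distance two of $X$.

The paths are cyclically ordered around the connected set $U_i$. A connection of length at most two as above avoids $U_i$, so it cannot skip over a path. Each node of $X$ therefore causes $O(1)$ paths to be discarded.

On each remaining path, the second through $(d-2)$th nodes have their whole neighborhood of radius two inside $U_{i+d}$. Applying Corollary 6.6(2) to a minimum separator for $U_{i+d}$, we get
$$(d-3)\bigl(\kappa_i-O(i+d)\bigr)\le O(\kappa_{i+d}).$$
The implied constants do not depend on $d$. Choose $d$ large, and then $c_0$ large. By induction, $\kappa_{i+d}\ge2\kappa_i$ for $i=0,d,2d,\dots$. So the balls reach $\partial$ within $O(\log|\partial|)$ steps. ∎

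Let $Z_1$ consist of the nodes of $B_0$ and of the set given by Corollary 6.5 for $B_0$. By Lemma 6.7, every heavy vertex of every optimal defect graph is the image of a node of $Z_1$.

Consider the paths of $T_{B_0}$ of length at most $2c_1+2$ between two distinct copies of nodes of $Z_1$. Let $Z_2$ be the set of nodes of $R$ on these paths. It is polynomial by Corollary 5.2. Extend $B_0$ to a cut graph $B_1$ of polynomial size containing $Z_2$.

**Lemma 6.8.** *With respect to $B_1$, every junction is the center of a short tripod.*

*Proof.* We first show that $|S^+|=O(|N|)$ in Corollary 6.6. Each edge of $K$ starts or ends at most two strands. Hence all but $O(|N|)$ of the strands in part (4) have two heavy ends.

Such a strand gives a walk in $K$ of length at most $2c_1$. View this walk in $R'_{B_0}$. By Lemma 6.3 for $B_0$, it never returns to its first vertex. Its first face therefore lies on a path of length at most $2c_1$ between two distinct heavy vertices.

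By the definition of $Z_2$, this face belongs to $B_1$. It is thus on $\partial$, and so in $N$. There are only $O(|N|)$ edges between nodes of $N$. It follows that there are $O(|N|)$ such strands, and $|S^+|=O(|N|)$.

Now let $S$ be any set of junctions, with neighborhood $N(S)$ in the skeleton. Each component of $S$ has at least three neighbors, and its size is at most a constant times their number. By planarity, these numbers sum to $O(|N(S)|)$. Hence, for a constant $C$,
$$|S|\le C\,|N(S)|.\tag{$**$}$$
In particular, there are $O(|\partial|)$ junctions.

By Corollary 6.6(1) and Menger's theorem, every junction $x$ has three paths to $\partial$ that are disjoint except at $x$. We construct them by augmenting paths in the skeleton.

Suppose that the current system has fewer than three paths and has $\ell$ nodes. Let $S_i$ be the set of nodes outside the system that can be reached by an alternating walk using at most $i$ such nodes. Until $S_i$ meets $\partial$, these sets grow strictly, and $(**)$ gives
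$$|S_i|\le C\bigl(|S_{i+1}\setminus S_i|+\ell\bigr).$$
After $2C\ell$ steps they grow geometrically. So some augmentation adds only $O(\ell+\log|\partial|)$ nodes. Three augmentations give a short tripod. ∎

Extend $B_1$ to a cut graph $B_2$ of polynomial size that contains the set given by Corollary 6.5 for $B_1$. A minor that is admissible for $B_2$ is admissible for $B_1$ and $B_0$. We have proved the following.

**Proposition 6.9.** *If $G'$ is admissible for $B_2$, then no optimal marked embedding of $G'$ has a junction with respect to $B_2$.*

### 6.4 The size of $G$ is polynomial

*Proof of Theorem 1.3.* Put $B=B_2$, and let $b$ be the length of $\partial$. We show that $|E(G)|\le b^2/8$.

Suppose not. Apply Lemma 4.3 to $R_B$. We obtain opposite nodes $p,p'$ of the quadrangle of an edge $e$, with $p\notin\partial$. The corresponding elementary minor $G'$ is admissible, and distances between nodes of $\partial$ are the same in $R_B$ and $R'_B$. Take an optimal marked embedding of $G'$. By Proposition 6.9, every segment joins two nodes of $\partial$.

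We claim that any segment $W$ can be replaced by the image $Q$ of a shortest path of $R_B$ with the same ends, keeping the marked embedding optimal. Both $W$ and $Q$ are shortest paths in $R'_B$, by Lemma 6.2(2) and the choice of $G'$. Their common nodes thus occur in the same order. Apply Lemma 6.1 between each two consecutive common nodes where they differ. The new defect graph is contained in $(K\setminus W)\cup Q$, so it has no more faces and no more edges than $K$. This proves the claim.

The shortest path of $R_B$ used here does not contain both $p$ and $p'$, since otherwise the distance would drop in $R'_B$.

Call a corner at $p$ or $p'$ *private* if it is not on the quadrangle of $e$. We can arrange that one of $p,p'$ has only good private corners:

- If $z\notin\partial$, then at most one segment contains $z$. Replace it as above.
- If $z\in\partial$, then $p'\in\partial$. Replace, one at a time, the segments that start with a private corner of $p$. Each replacement removes one such corner from $K$ and adds none. Proposition 6.9 continues to apply after each step.

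Let $q\in\{p,p'\}$ have only good private corners. If $G'=G-e$, then the boundary of the face $q$, without $e$, is a facial subwalk of $\Pi$. We draw $e$ alongside it. If $G'=G/e$, then the edges at $q$ other than $e$ are consecutive in the rotation at $z$. We split them off and restore $e$.

In both cases $G$ embeds in $S_h$, a contradiction. Since $b$ is polynomial, the theorem follows. ∎

## 7 Conclusion

The largest excluded minor for $S_h$ has between $\Omega(h^2)$ and $h^{O(1)}$ edges. The largest number of nested contractible cycles is $\Theta(h)$, by Theorem 1.2 and Proposition 5.3.

Our exponent is large for two reasons. Proposition 5.4 loses a constant factor at every scale, and every possible junction is joined to the boundary by its own path. The last step of the proof is quadratic in the length of the boundary, as are the examples of Theorem 1.2.

**Open problem.** Does every excluded minor for $S_h$ have $O(h^2)$ edges?

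## Appendix: Lower bound for the excluded minors for an orientable surface

The *face-width* of an embedding is the least number of points in which a noncontractible closed curve meets the graph. Equivalently, it is half the length of a shortest noncontractible closed walk in the radial graph.

**Theorem A.1 ([FHRR95]).** *A graph embedded in the projective plane with face-width $r\ne2$ has genus $\lfloor r/2\rfloor$.*

*Proof of Theorem 1.2.* Put $r=2h+2$. Take $2r$ lines in general position in the projective plane. Choose $r$ of them nearly horizontal and $r$ nearly vertical, so that the arrangement contains a board of $(r-1)\times(r-1)$ cells.

Since the number of lines is even, the cells can be properly colored black and white. Let black be the larger class. Let $G$ have a vertex in each black cell and an edge through each crossing. Then $G$ has $\binom{2r}{2}=(2h+2)(4h+3)$ edges. There are $\binom{2r}{2}+1$ cells, which gives the stated number of vertices. The radial graph of $G$ is the adjacency graph of the cells.

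A noncontractible curve crosses every line, and a generic line crosses each exactly once. So $G$ has face-width $r$, and hence genus $h+1$.

Through any crossing, take a generic line passing through its two white angles, and another passing through its two black angles. They give noncontractible closed walks of length $2r-2$ in the radial graphs of $G-e$ and $G/e$, where $e$ is the edge at that crossing. A deletion or contraction lowers the face-width by at most one. These minors therefore have face-width $r-1\ge3$ and genus $h$. So $G$ is an excluded minor for $S_h$.

Now cut along the line at infinity, which passes through $r$ black cells. We obtain a connected plane graph whose outer face contains the copies $v_1,\dots,v_r,v'_1,\dots,v'_r$ of $r$ vertices, in this order. By Lemma 4.1, identifying each $v_i$ with $v'_i$ lowers $\chi$ by at most $r$. This embeds $G$ in $S_{h+1}$ and preserves every bounded face.

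The board has $h$ concentric rings of cells around its central cell. The black cells of any two consecutive rings contain a cycle of $G$ around the center. This gives $\lfloor h/2\rfloor$ disjoint nested contractible cycles. ∎

## References

[BHKY62] J. Battle, F. Harary, Y. Kodama and J. W. T. Youngs. Additivity of the genus of a graph. *Bull. Amer. Math. Soc.* 68 (1962).

[ER60] P. Erdős and R. Rado. Intersection theorems for systems of sets. *J. London Math. Soc.* 35 (1960).

[FHRR95] J. R. Fiedler, J. P. Huneke, R. B. Richter and N. Robertson. Computing the orientable genus of projective graphs. *J. Graph Theory* 20 (1995).

[HK25] S. Houdaigoui and K. Kawarabayashi. A quasi-polynomial bound for the minimal excluded minors for a surface. arXiv:2510.15212.

[HK26] S. Houdaigoui and K. Kawarabayashi. An almost quadratic bound for the minimal excluded minors for a surface. arXiv:2604.02796.

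[Lag98] J. Lagergren. Upper bounds on the size of obstructions and intertwines. *J. Combin. Theory Ser. B* 73 (1998).

[Moh98] B. Mohar. On the orientable genus of graphs with bounded nonorientable genus. *Discrete Math.* 182 (1998).

[Moh01] B. Mohar. Graph minors and graphs on surfaces. In *Surveys in Combinatorics 2001*, Cambridge University Press.

[MS03] B. Mohar and A. Schrijver. Blocking nonorientability of a surface. *J. Combin. Theory Ser. B* 87 (2003).

[MT01] B. Mohar and C. Thomassen. *Graphs on Surfaces*. Johns Hopkins University Press, 2001.

[PPSL18] M. Pilipczuk, M. Pilipczuk, P. Sankowski and E. J. van Leeuwen. Network sparsification for Steiner problems on planar and bounded-genus graphs. *ACM Trans. Algorithms* 14 (2018).

[Ran97] S. P. Randby. Minimal embeddings in the projective plane. *J. Graph Theory* 25 (1997).

[RS90] N. Robertson and P. D. Seymour. Graph minors. VIII. A Kuratowski theorem for general surfaces. *J. Combin. Theory Ser. B* 48 (1990).

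[Sch92] A. Schrijver. On the uniqueness of kernels. *J. Combin. Theory Ser. B* 55 (1992).

[Sey93] P. D. Seymour. A bound on the excluded minors for a surface. Manuscript, 1993.

[Tho97] C. Thomassen. A simpler proof of the excluded minor theorem for higher surfaces. *J. Combin. Theory Ser. B* 70 (1997).
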